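\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tmix}{\tau_{\mathrm{mix}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Cutoff for a Constrained Ising Process]{Cutoff and Front Speed for a Constrained Ising Process on the Torus at Low Density}
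\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-spin facilitated kinetically constrained Ising process (FA1f) on the torus $\Z_L^d$, $d\ge2$, with $n=L^d$ sites and density $p\to0$. Pillai and Smith found its mixing time up to logarithmic factors when $p$ is of order $1/n$. We show that at larger densities the chain has cutoff, and we compute the mixing time to first order. In dimension two it is asymptotic to $\sqrt{n^3\log(1/p)/(8\pi p^3)}$ whenever $p\ge\log(n)^{12}/n$. In higher dimensions, on sufficiently large tori, it is asymptotic to an explicit multiple of $n^{1+1/d}p^{-3/2}$. These formulas come from the speed at which particles invade empty space, which we identify as a Fisher--KPP speed. The process is not monotone. Our main tool is a function that is exactly harmonic for its fast moves.
\end{abstract}

\maketitle

\section{Introduction}

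Kinetically constrained Ising processes (KCIPs) were proposed by Fredrickson and Andersen \cite{FA} as models of glassy dynamics. They are Glauber dynamics for a product measure in which a site may be updated only when its neighbourhood permits. In the simplest of them, the FA1f process, one occupied neighbour is enough. The regime of physical interest is that of small density $p$, and Aldous \cite{Ald} asked how long the process takes to mix there.

On a torus with $n$ sites, Pillai and Smith \cite{PS17,PS19} answered this question up to logarithmic factors for $p=c/n$, where the equilibrium has a bounded number of particles. When the equilibrium has many particles, a different mechanism takes over: a single particle must fill the empty torus, and it does so behind a travelling front. In this paper we compute the speed of this front as $p\to0$, in every dimension $d\ge2$, and deduce cutoff with the exact constant.

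We begin by defining the process. Let $n=L^d$. A configuration is a nonempty subset of $\Z_L^d$, whose elements are called particles. One step of the chain $\{X_k\}_{k\ge0}$ chooses a site uniformly at random. If this site has an occupied neighbour, it becomes occupied with probability $p$ and empty with probability $1-p$. Otherwise nothing happens. Let $\mu$ be the Bernoulli$(p)$ product measure. The stationary distribution $\mu^+$ is $\mu$ conditioned on being nonempty, and
\[
\tmix(\epsilon)=\min\Big\{k:\ \max_{X_0}\|\P[X_k\in\cdot\,]-\mu^+\|_{\mathrm{TV}}<\epsilon\Big\}.
\]
We write $\{\eta_t\}_{t\ge0}$ for the continuous-time version, in which each site is chosen at rate $1$. This version is also defined on $\Z^d$.

Let $\cH$ be the following electrical network. Start from $\Z^d$ and glue the origin and its $2d$ neighbours into one vertex $o$. Give conductance $\frac23$ to each edge leaving $o$, and conductance $1$ to every other edge. For $d\ge3$, let $\cC_d\in(0,\infty)$ be the effective conductance from $o$ to infinity. Set
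\begin{equation}\label{EqScales}
\gamma=\begin{cases}2\pi p^2/\log(1/p),& d=2,\\ \frac12\cC_d\,p^2,& d\ge3,\end{cases}
\qquad \tau=\frac1\gamma,\qquad \xi=\sqrt{\frac{p\tau}{2}},\qquad v=\frac{2\xi}{\tau}=\sqrt{2p\gamma}.
\end{equation}

Our main result is:

\begin{thm}[Cutoff on the Torus]\label{ThmMain}
Fix $d\ge2$. Let $p\to0$, and let $L\ge p^{-(d-1)/2}\log(n)^{d+4}$. Then for every fixed $0<\epsilon<1$,
\[
\tmix(\epsilon)=(1+o(1))\,n\,\frac{\sqrt d\,L}{2v}.
\]
In particular, if $d=2$, $p\to0$ and $p\ge\log(n)^{12}/n$, then
\[
\tmix(\epsilon)=(1+o(1))\sqrt{\frac{n^3\log(1/p)}{8\pi p^3}}.
\]
\end{thm}

\begin{remark}
For $d=2$, the theorem covers all vanishing densities that exceed $1/n$ by a power of $\log(n)$. Some such condition is needed. At $p=c/n$ the mixing time is at least of order $n^3\log(n)$ \cite{Sha}, which is larger than the formula above. We do not treat the window between these two regimes. For $d\ge3$ we expect, but do not prove, that the exponent $\frac{d-1}{2}$ can be lowered to $\frac12$.

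There is no upper bound on $L$. So for a fixed small $p$ and all large $L$, the theorem determines the mixing time up to a factor that tends to $1$ as $p\to0$.
\end{remark}

The quantity $\sqrt d\,L/2$ is the Euclidean diameter of the torus. The next theorem says that $v$ is the speed of the front. Distances and balls are Euclidean.

\begin{thm}[Speed of the Front]\label{ThmSpeed}
Fix $d\ge2$ and $0<\epsilon<1$. There are constants $p_0,\theta,C>0$ such that the following hold for all $p\le p_0$ and $u\ge0$, on $\Z^d$ and on every torus with $L\ge p^{-1/2}\log(1/p)^2$.
\begin{enumerate}
\item[(a)] If $\eta_0=\{x\}$, then
\[
\P\big[\eta_t\not\subset B(x,(1+\epsilon)vt+u\xi)\text{ for some }t\ge0\big]\le C\log(1/p)\,e^{-u/2}.
\]
\item[(b)] For every nonempty $\eta_0$, every site $y$ and every $t$ with $(1-\epsilon)vt\ge\dist(y,\eta_0)$,
\[
\P[\dist(y,\eta_t)>u\xi]\le Ce^{-\theta u}.
\]
\end{enumerate}
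\end{thm}

\begin{corollary}[Shape at Low Density]\label{CorShape}
Fix $d\ge 2$ and $0<\epsilon<1$, and let $p$ be small enough. Start the process on $\Z^d$ from $\{0\}$. Almost surely, for all large $t$, the set of sites that have been occupied by time $t$ contains all sites of $B(0,(1-\epsilon)vt)$ and is contained in $B(0,(1+\epsilon)vt)$.
\end{corollary}

The main difficulty is that the process is not monotone, so we cannot follow a few particles and discard the others. On the time scale $\tau$, collisions are as frequent as successful branchings. Each collision may displace a particle in a direction chosen by its environment. We show that, starting from \emph{any} configuration, a tagged particle has only polylogarithmically many collisions in time $\tau$. Their total effect is then negligible compared to $\xi$.

\subsection{Related Work}

For $p=c/n$, the papers \cite{PS17,PS19} show that $\tmix$ is at least of order $n^3$, and at most of order $n^3\log(n)$ for $d\ge3$ and $n^3\log(n)^{14}$ for $d=2$. Hartarsky, Martinelli and Toninelli \cite{HMT} improved the second bound and treated other graphs, by comparison with a monotone branching and coalescing exclusion process. We use their comparison of Dirichlet forms in Section \ref{SecProof}. The time scales $p^{-2}\log(1/p)$ and $p^{-2}$ appear in the study of the stationary process \cite{CMRT,Sha}. The picture of diffusing, branching and coalescing particles is standard in physics \cite{JMS}.

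Out of equilibrium, convergence \cite{BCMRT}, linear mixing \cite{HT} and, in dimension one, a front speed \cite{BDT} and cutoff \cite{Ert} have been proved when $p$ is large enough. The survey \cite{MST} conjectures linear mixing for all $p$ and explains the obstacles at small $p$. See \cite{Chl} for recent progress on oriented models, and \cite{GM} for models with added noise.

The closest analogue of Theorem \ref{ThmSpeed} is the computation by Durrett, Foo and Leder \cite{DFL} of the speed of the weakly biased voter model; see also \cite{FGLS}. Following \cite{DZ}, they approximate branching and coalescing walks by branching Brownian motion, counting a branching only after the two particles have separated. We borrow this idea. Their arguments rest on additivity and duality, which we replace by the estimates of Sections \ref{SecDrift} and \ref{SecTag}.

\subsection{General Notation}

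Put $\kappa=\log(1/p)$. Asymptotic statements refer to $p\to0$. They are uniform in the initial configuration and in $L\ge\kappa^2p^{-1/2}$, with $L=\infty$ allowed. Constants $c,C$ may change from line to line and depend only on $d$ and on parameters declared fixed. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $O(p^k)$ for every $k$. We write $\Delta w(x)=\sum_{y\sim x}(w(y)-w(x))$ and $|\nabla w|(x)=\max_{y\sim x}|w(y)-w(x)|$. Standard facts about random walks and networks are taken from \cite{LL,LP}.

\section{A Roadmap for the Proof}

We construct $\eta_t$ from independent Poisson processes of \emph{birth marks} (rate $p$) and \emph{death marks} (rate $1-p$) at each site. A mark acts only if its site has an occupied neighbour. The \emph{free process from $A$} is the process started from $A$ and driven by the same marks.

A \emph{cluster} is a connected component of the configuration. Clusters of sizes one, two and three are \emph{isolated particles}, \emph{dimers} and \emph{trimers}. A \emph{seed} is a set consisting of one site or two adjacent sites. A \emph{flip} is a change of state at one site. It is \emph{irregular} if the particle that is created or removed belongs to a cluster of size at least three.

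An isolated particle moves by forming a dimer and losing one of its ends, and so performs a random walk with generator $\frac p2\Delta$. It can split in two by forming a trimer and losing the centre. We will see that such splittings produce well-separated particles at rate $\gamma$. In the units $\tau$ and $\xi$, this suggests a branching Brownian motion with generator $\Delta$ and branching rate $1$, whose speed is $2$. To separate the particles we use the auxiliary scales
\[
\omega=e^{\sqrt\kappa},\qquad R=\frac{p^{-1/(2d-2)}}{\omega},\qquad r=\frac{R}{\omega^2},\qquad s=\frac{R^2}{p\,\omega^2}.
\]
The number $\omega$ exceeds every power of $\kappa$, but is $p^{-o(1)}$. The proof has five steps.

\begin{itemize}
\item[\textbf{Step 1.}] We prove a drift condition for a weighted number of particles, valid in every configuration (Section \ref{SecDrift}).
\item[\textbf{Step 2.}] We compute the branching rate $\gamma$ from the dynamics of two particles (Section \ref{SecTwo}).
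\item[\textbf{Step 3.}] We cover the process by small families, which the environment can only kill. This gives Theorem \ref{ThmSpeed}(a) (Section \ref{SecUpper}).
\item[\textbf{Step 4.}] We bound the number of collisions of a tagged particle (Section \ref{SecTag}). This lets us embed a branching Brownian motion in any environment, and gives Theorem \ref{ThmSpeed}(b) (Section \ref{SecLower}).
\item[\textbf{Step 5.}] We show that the chain mixes quickly once no large empty region is left (Section \ref{SecProof}).
\end{itemize}

\section{A Drift Condition for the Number of Particles}\label{SecDrift}

Let $w>0$ be a summable weight whose values at neighbouring sites have a ratio bounded by a constant. Write $\deg x$ for the number of occupied neighbours of $x$, and define
\[
\Phi=\sum_{x\in\eta}\frac{w(x)}{1+\deg x},\qquad E=\sum_{x\in\eta}w(x)\deg x,\qquad Q=\sum_{x\in\eta}w(x)\binom{\deg x}{2}.
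\]
For $w=1$, the function $\Phi$ is the Caro--Wei bound on the independence number \cite{AS}. Let $\cN_t$ be the sum of $w(y)$ over all irregular flips up to time $t$, where $y$ is the site of the flip. Let $\Lambda(\eta)$ be its rate of increase, and let $\cL$ be the generator of $\eta_t$. The key estimate is:

\begin{lemma}[Drift Condition]\label{LemDrift}
There are constants $a,A,c,C>0$ such that, for $Ap\le\alpha\le1$, the function $\Psi=\Phi+\alpha E+aQ$ satisfies
\begin{equation}\label{EqDrift}
\cL\Psi\le\frac p2\sum_{x\ \mathrm{isolated}}\Delta w(x)+Cp\alpha\Psi-c\Lambda-\frac\alpha2E.
\end{equation}
\end{lemma}

\begin{proof}
We first show that deaths contribute nothing to $\cL\Phi$. Consider the term of a particle $x$ with $\deg x=k\ge1$. The death of $x$ lowers it by $w(x)/(k+1)$. The death of any of its $k$ neighbours raises it by $w(x)/(k(k+1))$. All these deaths have rate $1-p$, so they cancel.

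A birth at an empty site $y$ with $k\ge1$ occupied neighbours changes $\Phi$ by
\[
\frac{w(y)}{1+k}-\sum_{x\in\eta,\ x\sim y}\frac{w(x)}{(1+\deg x)(2+\deg x)}.
\]
If all these neighbours are isolated, this equals
\[
\frac12\sum_{x\in\eta,\ x\sim y}(w(y)-w(x))-\Big(\frac k2-\frac1{k+1}\Big)w(y).
\]
The last coefficient is $0$ for $k=1$ and at least $\frac23$ for $k\ge2$. If some neighbour is not isolated, the change is at most $w(y)+\frac12\sum(w(y)-w(x))$, with the sum over isolated neighbours. The sites $y$ of this second kind have total weight at most $CE$.

Let $I$ be the total weight of the sites at which a birth would be irregular. We have shown that
\[
\cL\Phi\le\frac p2\sum_{x\ \mathrm{isolated}}\Delta w(x)-\frac23pI+CpE.
\]
Occupied edges and occupied paths of length two disappear at rate at least $1$, and the latter are created only by irregular births. Therefore
\begin{equation}\label{EqEdges}
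\cL E\le-E+Cp\Phi,\qquad \cL Q\le-Q+CpI.
\end{equation}
Every particle in a cluster of size at least three lies on an occupied path of length two, so $\Lambda\le pI+CQ$. Taking $a$ small and $A$ large gives \eqref{EqDrift}.
\end{proof}

Note that $\Psi$ is comparable to $\sum_{x\in\eta}w(x)$. Our basic weights are
\[
w_{z,\ell}(x)=\exp\big(-\sqrt{1+|x-z|^2/\ell^2}\big).
\]
On the torus, weights defined on $\Z^d$ are summed over lifts. The weight $w=w_{z,\ell}$ is comparable to $e^{-|x-z|/\ell}$ and satisfies $|\nabla w|\le Cw/\ell$ and $|\Delta w|\le Cw/\ell^2$.

\begin{corollary}[Moment Bounds]\label{CorMoments}
Let $\kappa\le\ell\le p^{-1/2}$, $w=w_{z,\ell}$ and $\alpha=A(p+\ell^{-2})$.
\begin{enumerate}
\item[(i)] $\E[\Psi(\eta_t)+c\cN_t]\le e^{Cpt/\ell^2}\Psi(\eta_0)$.
\item[(ii)] If $T=O(\ell^2/p)$, then $\P[z\in\eta_t\text{ for some }t\le T]\le C\sum_{x\in\eta_0}e^{-|x-z|/\ell}$.
\item[(iii)] Suppose either that $w_t=w$ and $T=O(\ell^2/p)$, or that $d\ge3$, $w_t=e^{(T-t)p\Delta/2}w$ and $T=O(p^{-2})$. Then
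\[
\P\Big[\sup_{t\le T}\sum_{x\in\eta_t}w_t(x)\ge u\Big]\le\exp\Big(C\sum_{x\in\eta_0}w_0(x)-cu\Big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{EqDrift}, $e^{-Cpt/\ell^2}(\Psi(\eta_t)+c\cN_t)$ is a supermartingale. This gives (i), and Doob's inequality gives (ii).

For (iii), put $b_t=1$ in the first case and $b_t=(1+p(T-t)/\ell^2)^{-d/2}$ in the second. In both cases
\[
w_t\le Cb_t,\qquad|\nabla w_t|\le \frac{Cw_t}{\ell},\qquad|\partial_tw_t|\le Cpw_t,\qquad\partial_tw_t+\frac p2\Delta w_t\le \frac{Cpb_t}{\ell^2}w_t.
\]
Build $\Psi_t$ from $w_t$ and $\alpha_t=A(p+b_t\ell^{-2})$. Its time derivative contributes $\partial_tw_t(x)$ for each isolated $x$, and at most $CpE$ for the other particles. If $A$ is large enough, \eqref{EqDrift} gives
\[
(\partial_t+\cL)\Psi_t\le Cp\alpha_t\Psi_t-c\Lambda-\tfrac14\alpha_tE.
\]
An irregular flip at $y$ changes $\Psi_t$ by $O(w_t(y))$, and a regular one by $O((\ell^{-1}+\alpha_t)w_t(y))$. Hence the jumps are bounded, and the sum of their squares grows at rate at most $C\Lambda+C\alpha_t(p\Psi_t+E)$.

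For a small constant $\theta$, the negative terms above absorb the second-order terms in $\cL e^{\theta\Psi_t}$. It follows that $\exp\big(\theta e^{-\int_0^t\beta}\,\Psi_t\big)$ is a supermartingale, where $\beta_t=Cp\alpha_t$. In both cases $\int_0^T\beta=O(1)$, and Doob's inequality completes the proof.
\end{proof}

\section{Two Particles: The Branching Rate}\label{SecTwo}

Start the process from a seed. It alternates between an isolated particle and a dimer until it forms a trimer. An isolated particle becomes a dimer at rate $2dp$, and a dimer turns into a trimer with probability
\[
\vartheta=\frac{(4d-2)p}{2(1-p)+(4d-2)p}=(1+o(1))(2d-1)p.
\]
Up to symmetries of the lattice, the trimer is independent of the past and consists of a centre and a uniformly chosen pair of its neighbours.

\begin{defn}[Trial]
The \emph{trial} starts when this trimer is formed and ends at the first of the following events. It \emph{fails} if the configuration becomes a seed. It \emph{succeeds} if the configuration consists of two particles at distance at least $r$. It is \emph{aborted} if a fourth particle appears, if a particle reaches distance $R$ from the centre of the initial trimer, or if the trial has lasted for time $s/\omega$.
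\end{defn}

The key result of this section is:

\begin{lemma}[Branching Rate]\label{LemTrial}
The trial is aborted with probability $O(1/\omega)$. Its probability of success $q$ satisfies
\[
2d(2d-1)p^2q=(1+o(1))\gamma.
\]
In particular, $q\ge c/\kappa$.
\end{lemma}

\begin{proof}
Consider two isolated particles with difference $z$. Let $m(z)$ be the number of their common neighbours. This is also the number of edges from $z$ to $o$ in $\cH$.

A \emph{round} consists of a birth and the flip that follows it. The birth is uniform over $4d-m(z)$ sites. Except with probability $O(p)$, the next flip is the death of a uniformly chosen non-isolated particle. A birth at a common neighbour therefore leads to a dimer with probability $\frac23$, and back to $z$ otherwise. Any other birth moves one of the particles with probability $\frac12$, and each neighbour $z'\neq o$ of $z$ in $\cH$ is reached through two such births. So, up to an error of probability $O(p)$ per round, \emph{the difference performs a lazy version of the random walk on $\cH$, absorbed at $o$}.

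Apart from absorption, $|z|^2$ has drift at least $c$ per round. The expected number of rounds in a trial is thus $O(r^2)$. A fourth particle appears with probability $O(pr^2)=O(1/\omega)$. The expected duration is $O(r^2/p)=O(s/\omega^2)$, so the time limit is reached with probability $O(1/\omega)$. By Corollary \ref{CorMoments}(ii) with $\ell=\sqrt{ps}=R/\omega$, the distance limit is not reached w.v.h.p. This proves the first claim.

Let $h(z)$ be the probability that the walk on $\cH$ from $z$ reaches $\{|z|\ge r\}$ before $o$. The effective conductance between $o$ and this set is $\cC(r)=\frac23\sum_zm(z)h(z)$. The centre of the initial trimer dies first with probability $\frac13+O(p)$. The difference of its ends is $z$ with probability $m(z)/(2d(2d-1))$. Hence
\[
q=\frac{\cC(r)}{4d(2d-1)}+O(1/\omega).
\]
If $d\ge3$, then $\cC(r)\to\cC_d$. If $d=2$, then $1/\cC(r)=\frac1{2\pi}\log r+O(1)$. Indeed, this holds for $\Z^2$, and by Thomson's principle our finite modification changes the resistance by $O(1)$. Since $\log r=(\frac12+o(1))\kappa$ when $d=2$, in both cases $\frac12p^2\cC(r)=(1+o(1))\gamma$.
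\end{proof}

We also need to know that nearby particles collide, whatever surrounds them.

\begin{lemma}[Collisions]\label{LemPair}
Let $\kappa\le\rho\le(\kappa^4p)^{-1/d}$, and let $x,x'$ be distinct isolated particles of $\eta_0$ with $|x-x'|\le\rho$. Let $\zeta$ be the free process from $\{x,x'\}$. Let $\sigma$ be the time of the first irregular flip of $\eta$ at a site in or adjacent to $\zeta$. Before $\sigma$, the set $\zeta$ is a union of clusters of $\eta$. With probability at least $c\rho^{2-d}/\kappa$, we have $\sigma\le C\rho^2/p$ and this flip lies within distance $\kappa^2\rho$ of $x$.
\end{lemma}

\begin{proof}
The first claim follows by induction over the flips, since a regular flip does not merge clusters. It implies that $\sigma$ is at most the time of the first irregular flip of $\zeta$, so it is enough to study $\zeta$.

The difference of its two particles is a lazy simple random walk until they have a common neighbour. This happens within $\rho^2$ rounds with probability at least $c\rho^{2-d}/\log\rho$. The next birth is then irregular with probability at least $c$. A fourth particle appears during these rounds with probability $O(p\rho^2)=O(\rho^{2-d}\kappa^{-4})$, which is negligible. W.v.h.p.\ the rounds take time at most $C\rho^2/p$, and by Corollary \ref{CorMoments}(ii), $\zeta$ stays in $B(x,\kappa^2\rho/2)$.
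\end{proof}

\section{Upper Bound on the Speed}\label{SecUpper}

In this section we prove Theorem \ref{ThmSpeed}(a). We cover $\eta_t$ by possibly overlapping families.

\begin{defn}[Families]
A \emph{family} starts at a stopping time as a seed contained in $\eta$. It gains a site $y$ whenever a birth mark falls on a neighbour $y$ of the family, even if $y$ was already occupied in $\eta$. It loses a site whenever that site is removed from $\eta$. Thus it remains a subset of $\eta$. It agrees with the free process from its seed until it loses one of its isolated sites; we call this a \emph{killing}.

The family ends at the first killing or at the end of the first trial of its free process, whichever comes first. If what remains is a seed, this starts one new family. Otherwise each remaining particle starts a new family.
\end{defn}

A killing before the trial leaves nothing, and a killing during the trial leaves a seed. Whatever the environment does, the number of children is therefore at most $1$, $2$ or $4$, according as the trial of the free process fails, succeeds or is aborted.

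\begin{proof}[Proof of Theorem \ref{ThmSpeed}(a)]
Take $x=0$ and start with the single family $\{0\}$. On the torus, lift positions to $\Z^d$ along the genealogy. Fix a vector $\lambda$ with $|\lambda|=1/\xi$, and let $\beta=(2+\epsilon)\gamma$. A family that starts at time $t$ is given the \emph{mass} $e^{\lambda\cdot y-\beta t}$, where $y$ is a site of its seed.

Consider a family that starts from one particle. Let $y_0,\dots,y_G$ be the successive positions of its free process as an isolated particle before the trial, reached at times $t_0<\dots<t_G$. Then $\P[G=j]=\vartheta(1-\vartheta)^j$. Each completed excursion includes an exponential waiting time of rate $2dp$, and moves the particle to a uniform neighbour with probability $\frac12$. It therefore multiplies $e^{\lambda\cdot y_j-\beta t_j}$, on average, by at most
\[
\varphi=\frac{2dp}{2dp+\beta}\Big(\frac12+\frac1{2d}\sum_{i=1}^d\cosh\lambda_i\Big)=1-\frac{(1+\epsilon)\gamma}{2dp}+O(p^2).
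\]
Here we used $\frac p2|\lambda|^2=\gamma$. By Lemma \ref{LemTrial},
\[
\sum_{j\ge0}\vartheta(1-\vartheta)^j\varphi^j=\frac1{1+(1+\epsilon+o(1))q}.
\]
The children start after time $t_G$ and within distance $R+C$ of $y_G$, and $|\lambda|R=O(1/\omega)$. So their expected total mass, relative to that of the parent, is at most
\[
\frac{1+q+O(1/\omega)}{1+(1+\epsilon+o(1))q}\le1-\frac c\kappa.
\]
Starting from a dimer changes this bound by a factor $1+O(p+|\lambda|)$, which is harmless.

By the strong Markov property, the expected total mass of all families is at most $C\kappa$. Using both $\lambda$ and $-\lambda$, we see that only finitely many families start in any bounded time interval. Every particle is born next to an existing one, so by induction the families cover $\eta_t$ at all times.

Since $\varphi\le1$, the sequence $e^{\lambda\cdot y_j-\beta t_j}\mathbf 1_{j\le G}$ is a supermartingale. By Doob's inequality, a family of mass $m$ ever contains a site $y$ with $\lambda\cdot y-\beta t\ge u/2$ with conditional probability at most $Cme^{-u/2}$. Summing over families,
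\[
\P[\lambda\cdot y-\beta t\ge u/2\text{ for some }t\text{ and }y\in\eta_t]\le C\kappa e^{-u/2}.
\]
Now $\beta\xi=(1+\frac\epsilon2)v$. We conclude by letting $\xi\lambda$ run over a finite set of unit vectors $e$ for which $|y|\le(1+\frac\epsilon4)\max_e e\cdot y$ for all $y$.
\end{proof}

\section{A Tagged Particle in an Arbitrary Environment}\label{SecTag}

Tag one particle of $\eta_0$. When the tagged particle dies, it has an occupied neighbour, and the tag moves to the first such neighbour in a fixed order of the directions. Let $Y_t$ be the position of the tag, lifted to $\Z^d$. Let $N_t$ be the number of irregular flips up to time $t$ that occur within distance $2$ of the tag. The tag is \emph{crowded} if another particle lies within distance $R$ of it. The key result of this section is:

\begin{prop}[Few Collisions]\label{PropTag}
Fix $K>0$. Uniformly in $\eta_0$ and in the tagged particle:
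\begin{enumerate}
\item[(i)] $\E\exp(N_{K\tau}/\kappa^{C})\le2$ for some constant $C$.
\item[(ii)] For any $t_0\ge0$, the expected number of times $t_0+js\le K\tau$, $j=0,1,\dots$, at which the tag is crowded is $o(\tau/s)$.
\end{enumerate}
\end{prop}

\subsection{The Random Walk Behind the Tag}

Whenever a particle is born at a neighbour $y$ of the isolated tag, look ahead to see which of the sites $Y_t$ and $y$ is the first to receive a death mark. If it is $Y_t$, let a process $M$ jump by $y-Y_t$ at the time of the birth. The answer is a fair coin, independent of the past and of the birth marks. The tag cannot be isolated again until this death mark has occurred.

Hence, in the filtration enlarged by these coins, $M$ is a random walk from $0$ with generator $\frac p2\Delta$ that runs only while the tag is isolated. While two tags are more than $10$ apart, they use different marks, so the difference of their walks is a time-changed simple random walk.

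Each jump of $Y$ is either counted by $N$ or takes place in a dimer. That dimer was present at time $0$, or was made by a flip counted by $N$, or was made by a birth next to the isolated tag. In the last case $Y$ and $M$ make the same move, unless a flip counted by $N$ intervenes. Also, $Y$ jumps at rate $1-p$ when it is not isolated. Therefore
\begin{equation}\label{EqWalk}
|Y_t-Y_0-M_t|\le C(1+N_t),\qquad \E\int_0^t\mathbf 1_{\{Y_u\text{ not isolated}\}}\,du\le C(1+pt+\E N_t).
\end{equation}

\subsection{Decay of the Density}

The next proof begins with a pairing argument, as for coalescing random walks \cite{BG}.

\begin{lemma}[Density Bound]\label{LemDensity}
Let $\kappa^{8d}\le\ell\le p^{-1/2}$, and let $z$ be a site. W.v.h.p., the ball $B(z,\ell^{2/d})$ contains at most $\kappa^7$ particles at all times $t\in[\ell^2/p,4\ell^2/p]$.
\end{lemma}

\begin{proof}
Use the weight $w=w_{z,\ell}$, and put
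\[
\rho=(\ell^2\kappa^{-4})^{1/d},\qquad m=(\ell/\rho)^d=\ell^{d-2}\kappa^4,\qquad\delta=\rho^{2-d}/\kappa,\qquad u=C\rho^2/p.
\]
Partition space into boxes of diameter at most $\rho$ and side at least $c\rho$. Pair up the isolated particles in each box. Those left over have total weight at most $Cm$.

Apply Lemma \ref{LemPair} to each pair, noting that $\kappa^2\rho\le\ell$. Until their collision times, different pairs occupy different clusters, so one flip serves at most $2d$ pairs. Thus
\[
\E\cN_u\ge c\delta\Big(\sum_{x\ \mathrm{isolated}}w(x)-Cm\Big)\ge c\delta\big(\Psi(\eta_0)-CE(\eta_0)-Cm\big).
\]
By \eqref{EqEdges}, $\E E(\eta_t)\le C(e^{-t}+p)\ell^d\le Cm$ for $t\ge\kappa$. Moreover $pu/\ell^2=O(\delta/\kappa^3)$. So Corollary \ref{CorMoments}(i) and the Markov property give
\[
\E\Psi(\eta_{t+u})\le(1-c\delta)\,\E\Psi(\eta_t)+C\delta m,\qquad t\ge\kappa.
\]
We always have $\Psi\le C\ell^d$. After $C\kappa/\delta$ iterations, which take time $O(\ell^2/(p\kappa^2))$, we get $\E\Psi\le Cm$. At that time $\Psi\le2Cm$ with probability at least $\frac12$, whatever the initial configuration.

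There is room for $c\kappa^2$ such attempts before time $t_1=\ell^2/(2p)$, so w.v.h.p.\ one of them succeeds. Applying Corollary \ref{CorMoments}(iii) from the first success, we find that w.v.h.p.
\begin{equation}\label{EqCoarse}
\sum_{x\in\eta_t}w_{z,\ell}(x)\le\ell^{d-2}\kappa^5\qquad\text{for all }t\in[t_1,4\ell^2/p].
\end{equation}
This proves the lemma for $d=2$.

For $d\ge3$, let $T\in[\ell^2/p,5\ell^2/p]$ be an integer and let $w_t=e^{(T-t)p\Delta/2}w_{z,\ell^{2/d}}$. The kernel of $e^{(T-t_1)p\Delta/2}$ is at most $C\ell^{-d}e^{-2|x-y|/\ell}$, so $w_{t_1}\le C\ell^{2-d}w_{z,\ell}$. By \eqref{EqCoarse}, $\sum_{x\in\eta_{t_1}}w_{t_1}(x)\le C\kappa^5$. By Corollary \ref{CorMoments}(iii), w.v.h.p.\ $\sum_{x\in\eta_t}w_t(x)\le\kappa^6$ throughout $[T-1,T]$. On this interval $w_t\ge c$ on $B(z,\ell^{2/d})$. A union bound over $T$ completes the proof.
\end{proof}

\subsection{The Drift Condition Seen from the Tag}

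\begin{lemma}[Irregular Flips Near the Tag]\label{LemNear}
Let $\kappa^{8d}\le\ell\le p^{-1/2}$ and $2\le b\le\ell$. The expected number of irregular flips during $[\ell^2/p,4\ell^2/p]$ that occur within distance $b$ of the tag is at most $\kappa^{8d}b^{d-2}$.
\end{lemma}

\begin{proof}
We use a weight that moves with the tag. Let $R_0=\kappa^8$ and $f(z)=(1+|z|^2/R_0^2)^{1-d/2}$. For $d=2$ this function is constant. For $d\ge3$, its continuum Laplacian is $-d(d-2)R_0^d(R_0^2+|z|^2)^{-d/2-1}$, and its fourth derivatives are smaller by a factor $O(R_0^{-2})$. So $\Delta f\le0$ in both cases.

Set $w=\min(1,C_*fw_{0,\ell})$, with the constant $C_*$ chosen so that $w=1$ on $B(0,R_0)$. We have $|\nabla f|\le Cf/(R_0+|z|)$ and $|\nabla w_{0,\ell}|\le C(1+|z|)w_{0,\ell}/\ell^2$. The product rule then gives
\[
\Delta w\le\frac{Cw}{\ell^2},\qquad|\nabla w|\le\frac{Cw}{R_0+|z|}+\frac{Cw}{\ell}.
\]
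Taking the minimum with $1$ preserves these inequalities. Also $\sum_zw\le CR_0^{d-2}\ell^2$ and $\sum_z|\nabla w|\le CR_0^{d-2}\ell$.

If the cluster of the tag is a dimer $\{y,y'\}$, let $\bar w=\frac12(w(\cdot-y)+w(\cdot-y'))$. Otherwise let $\bar w=w(\cdot-Y)$. Define $\Psi$, $\Lambda$ and $\cN$ using the current weight $\bar w$, with $\alpha=Ap$.

The weight changes only at flips within distance $2$ of the tag. Near such a flip, the old and new weights both equal $1$. So the change in $\Psi$ is the sum of two separate terms, one from the configuration and one from the weight. The first has drift at most $Cp\ell^{-2}\Psi-c\Lambda$, by \eqref{EqDrift}. The second has three sources:
\begin{itemize}
\item Births next to the isolated tag give $\bar w$ the drift $\frac p2\Delta\bar w\le Cp\ell^{-2}\bar w$.
\item Deaths in the dimer of the tag give $\bar w$ no drift.
\item Each flip counted by $N$ causes an additional change in $\Psi$ of at most $Cg$, where $g=\sum_{y\in\eta}\max_{|z-y|\le3}|\nabla w|(z-Y)$.
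\end{itemize}
Flips counted by $N$ have weight $1$, so their rate is at most $\Lambda$. Altogether, the drift of $\Psi$ is at most
\begin{equation}\label{EqMoving}
Cp\ell^{-2}\Psi-(c-Cg)\Lambda.
\end{equation}

Starting at time $\ell^2/p$, stop if the tag is outside $B(Y_0,p^{-3})$, or if some ball of radius $\ell^{2/d}$ centred at a site of $B(Y_0,p^{-4})$ contains more than $\kappa^7$ particles. The tag jumps at rate at most $1$. So by Lemma \ref{LemDensity}, w.v.h.p.\ we do not stop before $4\ell^2/p$. Until we stop, summing over boxes of volume of order $\ell^2$ gives
\[
\Psi\le C\kappa^7R_0^{d-2},\qquad g\le C\kappa^7\big(R_0^{-1}+R_0^{d-2}/\ell\big)\le C/\kappa.
\]
By \eqref{EqMoving}, the expected increase of the stopped process $\cN$ is at most $C\kappa^7R_0^{d-2}$. Since $\bar w\ge cb^{2-d}$ within distance $b$ of the tag, this gives the claimed bound. The exceptional event is negligible by the Cauchy--Schwarz inequality, since the number of marks near the tag has second moment at most $p^{-C}$.
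\end{proof}

\subsection{Proof of Proposition \ref{PropTag}}

\begin{proof}[Proof of (i)]
Let $t_1=\kappa^{16d}/p$. By Lemma \ref{LemNear} with $b=2$ and dyadic values of $\ell$, we have $\E[N_{p^{-2}}-N_{t_1}]\le\kappa^{8d+2}$.

To handle $[0,t_1]$, we first confine the tag. Consider an interval $J=[t,t+1/(\kappa p)]$ with $t\ge\kappa$. Call a site \emph{open} if it has a birth mark in $[t-\kappa,t]\cup J$, or no death mark in $[t-\kappa,t]$. Sites are open independently, with probability at most $2/\kappa$.

Two adjacent sites that are not open cannot be occupied simultaneously during $J$. Otherwise both would have been occupied since time $t-\kappa$, and the first death mark on either would have acted. So during $J$ the tag moves only along edges with an open endpoint. By counting paths, w.v.h.p.\ no self-avoiding path of $\kappa^2$ such edges starts in $B(Y_0,p^{-3})$.

Thus w.v.h.p.\ the tag moves at most $\kappa^2$ in each of the consecutive intervals $J$ covering $[\kappa,t_1]$. The same holds in $[0,\kappa]$, since it jumps at rate at most $1$. It therefore stays within distance $\ell=\kappa^{16d+4}$ of $Y_0$ up to time $t_1$. By Corollary \ref{CorMoments}(i), the expected number of irregular flips in $B(Y_0,\ell+2)$ by time $t_1$ is at most $C\ell^d$.

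Markov's inequality now gives $\P[N_{p^{-2}}>\kappa^C]\le\frac12$, uniformly in the initial configuration and the tag. By the strong Markov property, $\P[N_{p^{-2}}>j(\kappa^C+1)]\le2^{-j}$ for all $j$. The interval $[0,K\tau]$ is covered by $O(\kappa)$ intervals of length $p^{-2}$. The Markov property and Jensen's inequality give (i), after increasing $C$.
\end{proof}

\begin{proof}[Proof of (ii)]
Write $t_j=t_0+js$ and $\ell=p^{-1/2}/\kappa$. Only $o(\tau/s)$ of the times $t_j$ precede $\ell^2/p$, and we ignore these.

Suppose first that the tag is not isolated at time $t_j$. Then one of three things happened during $[t_j-\kappa^2,t_j]$: a birth next to the isolated tag, a flip counted by $N$, or no death mark at the tag. The first and third have total probability $O(p\kappa^2)+e^{-\kappa^2/2}$. By (i), the second happens for at most $\kappa^C$ values of $j$ in expectation. Since $\tau/s\ge\omega$, this case contributes $o(\tau/s)$.

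Suppose next that the tag is isolated at time $t_j$, with another particle $y$ within distance $R$. We claim that, with conditional probability at least $cR^{2-d}/\kappa$, an irregular flip occurs within time $CR^2/p$ and within distance $3\kappa^2R$ of the tag.

If the cluster of $y$ has size at least three, an irregular flip near $y$ occurs no later than the next death mark at $y$. Otherwise, with probability at least $c$, that cluster is reduced to an isolated particle within one unit of time while the tag is undisturbed, and Lemma \ref{LemPair} applies. Meanwhile the tag moves at most $\kappa^2R$ w.v.h.p., by (i) and \eqref{EqWalk}. This proves the claim.

By Lemma \ref{LemNear} and the Markov property, the expected number of such flips in $[\ell^2/p,2K\tau]$ is at most $\kappa^CR^{d-2}$. Each serves at most $CR^2/(ps)$ values of $j$. So this case contributes at most
\[
\frac{\kappa^CR^{2d-2}}{ps}=\frac{\kappa^C\omega^{2-2d}}{p^2s}=o(\tau/s).\qedhere
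\]
\end{proof}

\section{Lower Bound on the Speed}\label{SecLower}

By branching Brownian motion we mean the process started from one particle at the origin, in which particles move independently with generator $\Delta$ on $\mathbb R^d$ and split in two at rate $1$. The key result of this section is:

\begin{lemma}[Embedded Branching Brownian Motion]\label{LemBBM}
Fix $K>0$, and let $x\in\eta_0$. There is a random finite set of particles of $\eta_{K\tau}$ whose displacements from $x$, divided by $\xi$, converge in distribution to the positions of branching Brownian motion at time $K$. The convergence is uniform in $\eta_0$, $x$ and $L$.
\end{lemma}

\begin{proof}
Divide $[0,K\tau]$ into \emph{windows} of length $s$, changing $s$ by a factor $1+o(1)$ if necessary.

\emph{The comparison process.} Run the process from a single tagged particle for time $s$. Let $S$ be the increment of its walk $M$. Let $\chi=1$ if its first trial starts before time $s-s/\omega$ and succeeds, and let $\chi=0$ otherwise. Since $p^{-1}\ll s\ll p^{-2}$, a trial starts by that time with probability $(1+o(1))2d(2d-1)p^2s$. By Lemma \ref{LemTrial}, Proposition \ref{PropTag}(i) and \eqref{EqWalk},
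\[
\P[\chi=1]=(1+o(1))\frac s\tau,\quad \E S=0,\quad\operatorname{Cov}S=(2+o(1))\frac{\xi^2s}{\tau}\,\mathrm{Id},\quad\E|S|^4=O\Big(\frac{\xi^4s^2}{\tau^2}\Big).
\]
Consider the branching random walk in which, in each window, every particle samples an independent copy of $(S,\chi)$, moves by $S$, and splits if $\chi=1$. After rescaling, its genealogy converges to that of a Yule process. Steps with $\chi=1$ are $o(\xi)$ in probability. By H\"older's inequality, conditioning on $\chi=0$ changes the mean of $S$ by $o(\xi s/\tau)$. Donsker's theorem, applied between branching times, shows that this walk converges to branching Brownian motion.

\emph{The coupling.} Start with one tag at $x$. Call a window \emph{clean} if no tag is crowded at its start. In a clean window, let $x_1,\dots,x_k$ be the positions of the tags. Run the free process from each $\{x_i\}$, and the free process from the remaining particles. By Corollary \ref{CorMoments}(ii) with $\ell=R/\omega$, w.v.h.p.\ the $i$th process stays in $B(x_i,R/3)$ and the last one avoids every $B(x_i,R/2)$.

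On this event, $\eta$ is the union of these free processes, and the first $k$ are determined by marks in disjoint balls. So the variables $(S_i,\chi_i)$ that they produce can be coupled w.v.h.p.\ with independent copies of $(S,\chi)$. We use these copies for the branching random walk. If $\chi_i=1$, then at the moment when the trial succeeds we put a new tag on the second particle.

In a window that is not clean, we create no tags, and the branching random walk uses fresh independent variables. Fix a large $k_0$. We stop if the number of tags exceeds $k_0$, if two tags come within distance $10$, if the coupling fails, or if the branching random walk splits in a window that is not clean.

\emph{Tags stay apart.} A new tag is at distance at least $r$ from all the others. By Proposition \ref{PropTag}(i) and \eqref{EqWalk}, with probability $1-o(1)$ the difference of two tags stays within $\kappa^C$ of a simple random walk that makes $O(\xi^2)$ steps. For $d\ge3$, this walk enters a ball of radius $2\kappa^C$ at distance at least $r$ with probability $o(1)$, by transience. For $d=2$ the probability is at most
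\[
o(1)+O\Big(\frac{\log(\kappa\xi/r)}{\log\xi}\Big)=o(1).
\]

\emph{Other windows are negligible.} Apply Proposition \ref{PropTag}(ii) to each tag from the time of its creation. The expected number of windows that are not clean is $o(\tau/s)$, so a splitting in one of them has probability $o(1)$. For each tag, the increments of $M$ over these windows form a martingale with variance $O(ps)\cdot o(\tau/s)=o(\xi^2)$. The same is true of the fresh steps.

The remaining discrepancies are $O(R)$ at each creation of a tag, and the errors in \eqref{EqWalk}. Both are $o(\xi)$ in probability. So, unless the branching random walk has more than $k_0$ particles, with probability $1-o(1)$ its particles are within $o(\xi)$ of the corresponding tags at time $K\tau$. Letting $k_0\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSpeed}(b)]
By Proposition \ref{PropTag}(i) and \eqref{EqWalk}, for fixed $K$ and small $p$,
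\begin{equation}\label{EqTagMoments}
\E|Y_{K\tau}-Y_0|\le C\sqrt K\,\xi,\qquad\sup_{t\le K\tau}\E e^{|Y_t-Y_0|/\xi}\le C_K,
\end{equation}
where $C$ does not depend on $K$.

For any unit vector $e$, the largest displacement of branching Brownian motion in direction $e$ at time $K$, divided by $K$, converges to $2$ in probability \cite{McK}. Let $x\in\eta_0$. By Lemma \ref{LemBBM}, if $K$ is large and then $p$ is small, with probability at least $1-\epsilon/8$ there is a particle $x+U\in\eta_{K\tau}$ with
\[
e\cdot U\ge(2-\epsilon/4)K\xi,\qquad|U|\le3\sqrt d\,K\xi.
\]
If there is no such particle, let $U$ be the displacement of the tag started at $x$. Fixing $K$ large enough, \eqref{EqTagMoments} gives
\[
\E[e\cdot U]\ge(2-\epsilon)K\xi,\qquad\E e^{|U|/\xi}\le C.
\]

Now let $x$ be a particle closest to $y$, and write $y-x=De$ with $D=\dist(y,\eta_0)$. Then
\[
\dist(y,\eta_{K\tau})\le|De-U|\le D-e\cdot U+\frac{|U|^2}{2D}.
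\]
If $D/\xi$ exceeds a large constant, then $|De-U|-D$ has mean at most $-(2-\frac32\epsilon)K\xi$. Its absolute value is always at most $|U|$. So for a small constant $\theta$, the function $V(\eta)=\exp(\theta\dist(y,\eta)/\xi)$ satisfies
\begin{equation}\label{EqLyap}
\E V(\eta_{K\tau})\le e^{-2\theta(1-\epsilon)K}V(\eta_0)+C
\end{equation}
for every nonempty $\eta_0$. By \eqref{EqTagMoments}, we also have $\E V(\eta_t)\le CV(\eta_0)$ for $t\le K\tau$. Iterating, and using $v=2\xi/\tau$,
\begin{equation}\label{EqLyap2}
\E V(\eta_t)\le C+C\exp\Big(\frac\theta\xi\big(\dist(y,\eta_0)-(1-\epsilon)vt\big)\Big).
\end{equation}
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorShape}]
The outer inclusion follows from Theorem \ref{ThmSpeed}(a), applied with $\epsilon/2$. For the inner one, fix $p$ and let the constants depend on it. From a configuration on which $V$ is bounded by a given constant, the site $y$ becomes occupied within time $K\tau$ with probability bounded below.

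Together with \eqref{EqLyap}, this shows that for a large constant $B$, the function $V+B$, set to zero once $y$ has been occupied, contracts in expectation by a fixed factor in time $K\tau$. So $y$ stays empty for time $t$ with probability at most $CV(\eta_0)e^{-ct}$.

Apply this from time $|y|/((1-\epsilon/2)v)$, when $\E V\le C$ by \eqref{EqLyap2} with $\epsilon/2$. The probability that $y$ has not been occupied by time $|y|/((1-\epsilon)v)$ is then at most $Ce^{-c|y|}$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}\label{SecProof}

Let $t_*=\sqrt d\,L/(2v)$, and fix a small $\delta>0$. The hypothesis gives $\kappa\le\log(n)$ and $np\to\infty$, and Theorem \ref{ThmSpeed} applies. The process $\eta_t$ is the chain $X_k$ run at the times of a Poisson process of rate $n$.

\subsection{Lower Bound}

Start from one particle. Since $L/\xi\ge\kappa$, Theorem \ref{ThmSpeed}(a) shows that, with probability $1-o(1)$, all particles stay within distance $(1-\delta)\sqrt d\,L/2$ of the starting point up to time $(1-3\delta)t_*$. With probability $1-o(1)$, the chain has made at least $(1-4\delta)nt_*$ steps by then.

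At least $cn$ sites lie outside this ball. Under $\mu^+$, one of them is occupied with probability $1-o(1)$. Hence $\tmix(\epsilon)\ge(1-4\delta)nt_*$ for small $p$.

\subsection{Upper Bound}

Partition the torus into boxes with sides between $\ell$ and $2\ell$, where $\ell=C\xi\log(n)$. Let $\mathcal B$ be the set of configurations in which some box has fewer than two particles. Apply Theorem \ref{ThmSpeed}(b) to two disjoint balls in each box. If $C$ is large enough, then $\P[\eta_t\in\mathcal B]\le n^{-20}$ for all $t\ge t_*/(1-\delta)$ and every initial state.

A Poisson variable of mean $k$ equals $k$ with probability at least $c/\sqrt k$, and $nt_*\le n^4$. Therefore
\begin{equation}\label{EqNoHoles}
\P[X_k\in\mathcal B]\le n^{-15}\qquad\text{for }\ nt_*/(1-\delta)\le k\le3nt_*.
\end{equation}

Let $c_x$ be the indicator that $x$ has an occupied neighbour. For a function $f$ on all subsets of the torus, put $D_xf(\eta)=f(\eta\cup\{x\})-f(\eta)$ and
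\[
\cE(f)=\sum_x\mu[c_x\Var_xf]=p\sum_x\mu[c_x(D_xf)^2].
\]
Here $\Var_x$ and $\Ent_x$ are taken in the coordinate $x$ only.

\begin{lemma}[Log-Sobolev Inequality with a Defect]\label{LemLSI}
Let $T_0=C\kappa\ell^d\log(n)/p$. For every probability measure $\nu$ with density $h$ relative to $\mu$,
\[
\Ent_\mu(h)\le T_0\,\cE(\sqrt h)+C\kappa n\,\nu(\mathcal B).
\]
\end{lemma}

\begin{proof}
We follow the comparison in \cite{HMT}. Let $f=\sqrt h$. The log-Sobolev inequality for the product measure \cite{DSC} states that
\[
\Ent_\mu(h)\le C\kappa p\sum_x\mu[(D_xf)^2].
\]
Let $x\sim y$. If both sites are empty, then
\[
D_xf(\eta)-D_yf(\eta)=D_xf(\eta\cup\{y\})-D_yf(\eta\cup\{x\}),
\]
and $p\mu(\eta)\le\mu(\eta\cup\{y\})=\mu(\eta\cup\{x\})$. If $y$ is occupied, then $D_yf=0$ and $c_x=1$. It follows that
\[
\sum_{x\sim y}\mu[(D_xf-D_yf)^2]\le Cp^{-2}\cE(f).
\]
Suppose that $\eta$ has a particle in every box. Then $x\mapsto D_xf(\eta)$ has a zero in every box. Effective resistances within a box are $O(\log n)$, so
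\[
\sum_x(D_xf)^2\le C\ell^d\log(n)\sum_{x\sim y}(D_xf-D_yf)^2.
\]
If instead some box is empty, then $\eta$ and $\eta\cup\{x\}$ both belong to $\mathcal B$. Since $(D_xf)^2\le h(\eta)+h(\eta\cup\{x\})$, such configurations contribute at most $2n\nu(\mathcal B)$ to $p\sum_x\mu[(D_xf)^2]$. Combining these bounds proves the lemma.
\end{proof}

Let $h_k$ be the density of $X_k$ relative to $\mu$, and let $H_k=\Ent_\mu(h_k)\le n\kappa$. An update at $x$ lowers the entropy by $\mu[c_x\Ent_xh_k]$, and $\Ent_xh\ge\Var_x\sqrt h$. By convexity of entropy, $H_{k+1}\le H_k-\frac1n\cE(\sqrt{h_k})$. For $k$ in the range of \eqref{EqNoHoles}, Lemma \ref{LemLSI} gives
\[
H_{k+1}\le H_k-\frac{H_k-n^{-10}}{nT_0}.
\]
So $H_k\le2n^{-10}$ after a further $CnT_0\log(n)$ steps. Since $1/v=\xi/p$, the hypothesis on $L$ gives
\[
\frac{T_0\log(n)}{t_*}\le\frac{C\xi^{d-1}\log(n)^{d+3}}{L}=O\big(\log(n)^{-1/2}\big).
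\]
These further steps are therefore $o(nt_*)$ in number. By Pinsker's inequality and $\|\mu-\mu^+\|_{\mathrm{TV}}=(1-p)^n\to0$, we conclude that
\[
\tmix(\epsilon)\le(1+o(1))\frac{nt_*}{1-\delta}.
\]
Letting $\delta\to0$ completes the proof of Theorem \ref{ThmMain}. \qed

\begin{thebibliography}{99}

\bibitem{Ald} D. Aldous. Open problems. \url{https://www.stat.berkeley.edu/~aldous/Research/OP/}.

\bibitem{AS} N. Alon and J. Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem{BCMRT} O. Blondel, N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli. Fredrickson--Andersen one spin facilitated model out of equilibrium. \emph{Markov Process. Related Fields}, 19, 2013.

\bibitem{BDT} O. Blondel, A. Deshayes and C. Toninelli. Front evolution of the Fredrickson--Andersen one spin facilitated model. \emph{Electron. J. Probab.}, 24, 2019.

\bibitem{BG} M. Bramson and D. Griffeath. Asymptotics for interacting particle systems on $\Z^d$. \emph{Z. Wahrsch. Verw. Gebiete}, 53, 1980.

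\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli. Kinetically constrained spin models. \emph{Probab. Theory Related Fields}, 140, 2008.

\bibitem{Chl} P. Chleboun. Linear time mixing and pre-cutoff for oriented kinetically constrained models. arXiv:2609.30585, 2026.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.}, 6, 1996.

\bibitem{DFL} R. Durrett, J. Foo and K. Leder. Spatial Moran models, II: cancer initiation in spatially structured tissue. \emph{J. Math. Biol.}, 72, 2016.

\bibitem{DZ} R. Durrett and I. Z\"ahle. On the width of hybrid zones. \emph{Stochastic Process. Appl.}, 117, 2007.

\bibitem{Ert} A. Ertul. Cutoff for the Fredrickson--Andersen one spin facilitated model. \emph{ALEA}, 19, 2022.

\bibitem{FGLS} J. Foo, E. B. Gunnarsson, K. Leder and K. Storey. Spread of premalignant mutant clones and cancer initiation in multilayered tissue. arXiv:2007.03366, 2020.

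\bibitem{FA} G. Fredrickson and H. Andersen. Kinetic Ising model of the glass transition. \emph{Phys. Rev. Lett.}, 53, 1984.

\bibitem{GM} M. G{\l}uchowski and G. Menz. Ergodicity without monotonicity: patch-positive spin systems. arXiv:2611.17861, 2026.

\bibitem{HMT} I. Hartarsky, F. Martinelli and C. Toninelli. Coalescing and branching simple symmetric exclusion process. \emph{Ann. Appl. Probab.}, 32, 2022.

\bibitem{HT} I. Hartarsky and F. L. Toninelli. Kinetically constrained models out of equilibrium. \emph{Probab. Math. Phys.}, 5, 2024.

\bibitem{JMS} R. Jack, P. Mayer and P. Sollich. Mappings between reaction--diffusion and kinetically constrained systems: $A+A\leftrightarrow A$ and the Fredrickson--Andersen model have upper critical dimension $d_c=2$. \emph{J. Stat. Mech.}, P03006, 2006.

\bibitem{LL} G. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

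\bibitem{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{MST} F. Martinelli, A. Shapira and C. Toninelli. Long time behaviour of one facilitated kinetically constrained models: results and open problems. arXiv:2510.20461, 2025.

\bibitem{McK} H. P. McKean. Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov. \emph{Comm. Pure Appl. Math.}, 28, 1975.

\bibitem{PS17} N. S. Pillai and A. Smith. Mixing times for a constrained Ising process on the torus at low density. \emph{Ann. Probab.}, 45, 2017.

\bibitem{PS19} N. S. Pillai and A. Smith. Mixing times for a constrained Ising process on the two-dimensional torus at low density. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 55, 2019.

\bibitem{Sha} A. Shapira. A note on the Fredrickson--Andersen one spin facilitated model in stationarity. arXiv:2005.13327, 2020.

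\end{thebibliography}
\end{document}
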